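\documentclass[12pt]{article}
\usepackage[a4paper,total={6.3in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\WF}{\mathrm{WF}}
\newcommand{\KWF}{{}^K\mathrm{WF}}
\newcommand{\gWF}{{}^{\bar k}\mathrm{WF}}
\newcommand{\OO}{\mathbb O}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfL}{\mathbf L}
\newcommand{\bfM}{\mathbf M}
\newcommand{\bfU}{\mathbf U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\n}{\mathsf n}
\newcommand{\AZ}{\mathsf{AZ}}
\newcommand{\Bn}{\mathcal B^\vee_{\mathsf n}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}

\title{The wavefront set of a unipotent representation}
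\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\bfG$ be an inner form of a split adjoint group over a $p$-adic field of large residue characteristic.
We determine the canonical unramified wavefront set of every irreducible unipotent representation of $\bfG$, with no assumption on the infinitesimal character.
It is a singleton, and its Sommers dual is the nilpotent orbit in the Langlands parameter of the Aubert--Zelevinsky dual, as conjectured by Okada.
In the final section we show that the singleton property does not extend to all representations of depth $0$.
\end{abstract}

\tableofcontents

\section*{Introduction}
Let $k$ be a $p$-adic field whose residue field $\F_q$ has sufficiently large characteristic, and let $K\subset\bar k$ be its maximal unramified extension.
Let $\bfG$ be a connected reductive $k$-group that splits over $K$, with complex dual group $G^\vee$.
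Near the identity, the character of an irreducible representation $X$ of $\bfG(k)$ is a combination of Fourier transforms of nilpotent orbital integrals.
The \emph{geometric wavefront set} $\gWF(X)$ consists of the maximal orbits over $\bar k$ that contribute.
For $X$ of depth $0$, Okada \cite{okada} refined it to the \emph{canonical unramified wavefront set} $\KWF(X)$, a set of equivalence classes of nilpotent orbits over $K$.
Such a class is determined by its geometric orbit together with its Sommers dual $d_S$, which is a nilpotent orbit of $G^\vee$.

Okada conjectured that $\KWF(X)$ is always a singleton.
For the spherical Arthur representation attached to a nilpotent orbit $\OO^\vee$ he proved that
\begin{equation}\label{eq:okada}
\KWF(X)=d_A(\OO^\vee,1),\qquad \gWF(X)=d(\OO^\vee).
\end{equation}
Here $d$ is the Barbasch--Lusztig--Spaltenstein--Vogan duality, and $d_A(\OO^\vee,1)$ is the class with geometric orbit $d(\OO^\vee)$ and Sommers dual $\OO^\vee$.
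For $X$ unipotent, let $\OO_X^\vee$ be the nilpotent orbit in the Langlands parameter of the Aubert--Zelevinsky dual $\AZ(X)$.
Ciubotaru, Mason-Brown and Okada extended \eqref{eq:okada}, with $\OO^\vee=\OO^\vee_X$, to the unipotent representations of inner forms of split groups that have real infinitesimal character \cite{cmo1,cmo2} or are supercuspidal \cite{cmosc}.
They also found a representation of $E_7$ for which \eqref{eq:okada} fails, and they recorded a conjecture of Okada on what remains true in general \cite[Section 1.4]{cmo2}.
Our first result is that conjecture.

\begin{theorem}[Section \ref{sec:proof}]\label{thm:main}
Let $\bfG$ be an inner form of a split adjoint group and $X$ an irreducible unipotent representation of $\bfG(k)$.
Then $\KWF(X)$ is a singleton and
$$d_S(\KWF(X))=\OO_X^\vee.$$
In particular $\gWF(X)$ is a single orbit, and $\gWF(X)\le d(\OO_X^\vee)$.
\end{theorem}

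To know $\KWF(X)$ it remains to name this orbit.
Call $X$ \emph{anti-tempered} if $\AZ(X)$ is tempered.
Such an $X$ has a parameter $(s,\n,\rho)$, where $s\in G^\vee$ is compact and $\n$ is nilpotent in the Lie algebra of the centraliser $Z(s)$.
The Langlands classification attaches to an arbitrary $X$ finitely many anti-tempered representations, which we call its \emph{limits} (Section \ref{sec:types}).
We write $E_6^*$ and $E_7^*$ for the non-split inner forms.

\begin{theorem}[Theorems \ref{thm:classical} and \ref{thm:exceptional}]\label{thm:formula}
Let $\bfG$ and $X$ be as above, with $\bfG$ simple.
Then $\gWF(X)$ is the largest of the geometric wavefront sets of the limits of $X$.
If $X$ is anti-tempered then $\gWF(X)=d(\OO^\vee_X)$, except in the following situations.
\begin{enumerate}
\item $\bfG$ is a quaternionic form of type $C$ or $D$. Then the partition of $\gWF(X)$ is the largest partition below that of $d(\OO_X^\vee)$ in which all multiplicities are even.
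\item Up to an unramified twist, $X$ appears in the following table.
\end{enumerate}
{\upshape\small
\begin{center}
\begin{tabular}{lllll}
$\bfG$&$\OO^\vee_X$&$X$&$\gWF(X)$&$d(\OO_X^\vee)$\\ \hline
$E_7,E_7^*$&$A_3+A_2+A_1$&one for each form, see \eqref{eq:four}&$A_4+A_1$&$A_4+A_2$\\
$E_8$&$D_5+A_2$&two, see \eqref{eq:four}&$A_4+2A_1$&$A_4+A_2$\\
$E_8$&$A_3+A_2+A_1$&induced from the first row&$E_6(a_1)+A_1$&$E_8(b_6)$\\
$E_7^*$&$A_3+A_2$&all&$D_5(a_1)$&$D_5(a_1)+A_1$
\end{tabular}
\end{center}}
\end{theorem}

\begin{corollary}\label{cor:spherical}
Let $\bfG$ be split adjoint.
Then \eqref{eq:okada} holds with $\OO^\vee=\OO_X^\vee$ for every irreducible spherical representation, whatever its Satake parameter.
If $\bfG$ has no factor of type $E_7$ or $E_8$, it holds for every irreducible unipotent representation.
\end{corollary}

The inequality in Theorem \ref{thm:main} is the unipotent case of the upper bound conjecture of Ciubotaru--Kim \cite{ck} and Hazeltine--Liu--Lo--Shahidi \cite{hlls}.
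That conjecture is proved for $G_2$ in \cite{ck}.
For split classical groups, Atobe and Ciubotaru \cite{ac} prove it under a hypothesis on twisted transfer, and prove the corresponding inequality of dimensions unconditionally.
The geometric wavefront set was already known for $\mathrm{GL}_n$ \cite{mw} and for the anti-tempered unipotent representations of $\mathrm{SO}_{2n+1}$ \cite{wald}.

It is natural to ask whether the singleton property holds throughout depth $0$, as conjectured in \cite{okada}.
It does for supercuspidal representations \cite{ags,cmosc}, and the counterexamples of Tsai \cite{tsai} have positive depth.
The answer is nevertheless negative.

\begin{theorem}[Section \ref{sec:example}]\label{thm:example}
The group $\mathrm{Sp}_{12}(k)$ has an irreducible representation $X$ of depth $0$ with $\gWF(X)=\{(6,6),(8,2,2)\}$.
In particular $\KWF(X)$ is not a singleton.
\end{theorem}

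By \cite{okada}, all of these are statements about restrictions to parahoric subgroups.
The difficulty for non-central $s$ is that these restrictions are twisted by a character that couples $s$ with the point of the building.
Section \ref{sec:types} sets this up, and uses the growth in $q$ of the Plancherel measure to compare the orbits on the two sides.
Section \ref{sec:classical} treats the classical groups by writing the generalised Springer symbol as a sum of two Lusztig symbols, an idea used for $\mathrm{SO}_{2n+1}$ by Waldspurger \cite{wald}.
Section \ref{sec:exceptional} treats the exceptional groups.
There we reduce to a finite list and argue case by case, using the standard tables in \cite{carter,sommers,spalt}.

\section{Types of Unipotent Representations}\label{sec:types}
\paragraph{Basic Notation}
Until Section \ref{sec:example} the group $\bfG$ is adjoint and inner to split, with absolute Weyl group $W$.
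The unipotent representations of a Levi subgroup are unramified twists of representations of its adjoint group, so we may argue by induction on the rank.
We write $b(\OO)$ for the dimension of the Springer fibre of a nilpotent orbit $\OO$, and $b(E)$ for the lowest harmonic degree of a Weyl group representation $E$.
Truncated induction is denoted by $j$.

For a point $x$ of the building let $\bfL_x$ be the reductive quotient of the parahoric subgroup and $\bfU_x$ its pro-unipotent radical.
A \emph{type} is an irreducible unipotent representation $\sigma$ of some $\bfL_x(\F_q)$.
It \emph{occurs} in $X$ if it is a constituent of $X^{\bfU_x}$.
Its Kawanaka wavefront set $\WF(\sigma)$ is a special orbit of $\bfL_x$, and it lifts to a nilpotent orbit over $K$.
Let $\OO(\sigma)$ be the geometric orbit of this lift and $\OO^\vee(\sigma)$ its Sommers dual.
We use the following results of \cite{okada}.
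\begin{enumerate}
\item[(W1)] View $\bfL_x$ as a pseudo-Levi subgroup. Then $\OO(\sigma)$ is the saturation of $\WF(\sigma)$. The Springer representation of $\OO^\vee(\sigma)$ is $j(E_\sigma)$, where $E_\sigma$ is the special representation of the family of $\sigma$. Thus $b(\OO^\vee(\sigma))$ is Lusztig's invariant $a(\sigma)$.
\item[(W2)] $\OO(\sigma)\le d(\OO^\vee(\sigma))$. For fixed $x$, the orbit $\OO^\vee(\sigma)$ is an order reversing function of $\WF(\sigma)$.
\item[(W3)] Order the pairs $(\OO,\OO^\vee)$ by the closure order on $\OO$ and its reverse on $\OO^\vee$. As $\sigma$ runs over the types of $X$, the set $\KWF(X)$ consists of the maximal pairs $(\OO(\sigma),\OO^\vee(\sigma))$, and $\gWF(X)$ of the maximal $\OO(\sigma)$.
\item[(W4)] Let $\n\in\OO^\vee$, with Springer fibre $\Bn$. Restrict $H^*(\Bn)$ to the Weyl groups of the $\bfL_x$, and view the constituents as types of the split group. All of them satisfy $\OO^\vee(\sigma)\ge\OO^\vee$, and one of them gives the pair $(d(\OO^\vee),\OO^\vee)$.
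\end{enumerate}

We use Lusztig's parameterisation \cite{lu95}, and write $X(s,\n,\rho)$ for the anti-tempered representation whose dual has parameter $(sq^{h/2},\n,\rho)$, with $h$ a neutral element for $\n$.
We call it \emph{real} if $s$ is central, and \emph{anti-discrete} if $\n$ is distinguished in a semisimple $Z(s)$.
The anti-tempered representations are the composition factors of the representations unitarily induced from anti-discrete ones, and under induction the orbit $\OO^\vee_X$ is replaced by its saturation.

For an arbitrary irreducible $X$, let $I$ be the dual of the standard module of $\AZ(X)$.
Then $X$ is a composition factor of $I$, and the other factors $X'$ satisfy $\OO^\vee_{X'}>\OO^\vee_X$ (see \cite{cmo1,cmo2}).
Twisting the inducing data by an unramified character does not change the types.
So $I$ has the same types as a sum of anti-tempered representations with orbit $\OO^\vee_X$, obtained by removing the positive twist.
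These are the \emph{limits} of $X$.

We have two tasks. The first is to prove the bound
\begin{equation}\tag{U}
\OO^\vee(\sigma)\ge\OO_X^\vee\quad\text{for every type $\sigma$ of $X$.}
\end{equation}
The second is to find a \emph{leading type} of $X$, by which we mean a type with $\OO^\vee(\sigma)=\OO^\vee_X$ and $\gWF(X)=\{\OO(\sigma)\}$.
Given (U), it follows from (W2) that a type of $X$ with pair $(d(\OO_X^\vee),\OO_X^\vee)$ is leading.
When such a type exists we say that $X$ is \emph{sharp}.
If $\OO^\vee_X$ is special, it is enough for sharpness to find a type with $\OO(\sigma)\ge d(\OO^\vee_X)$, because then $\OO^\vee(\sigma)\le d(\OO(\sigma))\le\OO^\vee_X$.
By \cite[Theorem 1.4.1]{cmo2} and \cite{cmosc}, real representations and supercuspidal representations satisfy (U) and are sharp.

\subsection{Restriction to Parahoric Subgroups}
Fix a cuspidal type $\sigma_0$ on a face $c$.
By \cite{lu95} there is an affine Weyl group $\cW=W_0\ltimes Q$ acting on the affine span of $c$, with the following property.
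For $x\in\bar c$, the types in the Harish-Chandra series of $\sigma_0$ correspond to the irreducible representations of the stabiliser $W_x$.
We identify $W_x$ with its image in $W_0$.

Suppose that $\sigma_0$ occurs in $X=X(s,\n,\rho)$.
Then $s$ determines a character of $Q$, again denoted by $s$.
The generalised Springer correspondence of $Z(s)$ attaches to $(\n,\rho)$ an irreducible representation $\tau$ of a reflection subgroup $W_s\subseteq W_0$ that fixes $s$.
We normalise it so that the largest orbit in a series corresponds to the trivial representation.
For a $W_s$-module $H$ put
$$\cE(s,H)=\Ind_{W_s\ltimes Q}^{\cW}(s\otimes H).$$
The following is the description of $X$ at $q\to1$; see \cite{reeder}, \cite{soll} and \cite[Sections 3 and 4]{cmo2}.

\begin{proposition}\label{prop:restriction}
There is a $W_s$-module $H$, which is the sum of $\tau$ and of representations attached to strictly larger orbits, such that the types of $X$ are, up to conjugacy, the constituents of $\cE(s,H)|_{W_x}$ for $x\in\bar c$.
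\end{proposition}

In particular, once (U) is known, the types of $X$ with $\OO^\vee(\sigma)=\OO_X^\vee$ all come from $\cE(s,\tau)$.
Put $W_{x,s}=W_x\cap W_s$, and let $\chi=\chi_{x,s}$ be its character $w\mapsto s(x-wx)$.
Mackey's formula reads
\begin{equation}\label{eq:mackey}
\cE(s,\tau)|_{W_x}=\bigoplus_{w\in W_x\backslash W_0/W_s}\Ind_{W_{x,ws}}^{W_x}(\chi_{x,ws}\otimes{}^w\tau).
\end{equation}
If $\cW$ has type $\tilde F_4$ or $\tilde E_8$ and $x$ is a vertex, then $\ker\chi$ is the subgroup generated by the reflections in $W_{x,s}$.
Indeed $Q+\Z x$ is the coweight lattice of $W_x$, and $\ker\chi$ is the stabiliser of an extension of $s$ to this lattice, so Steinberg's connectedness theorem applies.

\subsection{Parabolic Induction and the Plancherel Measure}
Let $X$ be parabolically induced from a representation $X_M$ of a Levi subgroup $\bfM$.
Up to conjugacy, its types are the constituents of the Harish-Chandra inductions from $\bfM_x$ to $\bfL_x$ of the types $\sigma_M$ of $X_M$.
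Such an induction has Kawanaka wavefront set $\Ind\WF(\sigma_M)$, the Lusztig--Spaltenstein induced orbit.
Similarly, if $\gWF(X_M)$ is a single orbit, then by \cite[II.1.3]{mw}
\begin{equation}\label{eq:mw}
\gWF(X)=\Ind_{\bfM}^{\bfG}\gWF(X_M).
\end{equation}
Recall also that $\Ind d(\OO^\vee_M)=d(G^\vee\cdot\OO_M^\vee)$.

\begin{lemma}\label{lem:induction}
If \textup{(U)} holds for the anti-discrete representations of all Levi subgroups of $\bfG$, including $\bfG$, then it holds for all irreducible unipotent representations of $\bfG(k)$.
\end{lemma}
\begin{proof}
It suffices to show that $\OO^\vee(\sigma)\ge G^\vee\cdot\OO^\vee(\sigma_M)$ when $\sigma$ is a constituent of the induction of $\sigma_M$.
Let $\n\in\OO^\vee(\sigma_M)$.
By (W1), $E_{\sigma_M}$ occurs in the cohomology of the Springer fibre of $\n$ in $M^\vee$, and this cohomology induces to $H^*(\Bn)$.
So the induction of $E_{\sigma_M}$ to the absolute Weyl group of $\bfL_x$ is contained in $H^*(\Bn)$.
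One of its constituents has Kawanaka wavefront set $\Ind\WF(\sigma_M)\ge\WF(\sigma)$.
Now apply (W4) and (W2).
\end{proof}

The next lemma compares generic degrees with formal degrees, in the spirit of \cite{reeder}.

\begin{lemma}\label{lem:plancherel}
Let $\sigma$ be a type.
The maximum of $\dim\OO_X^\vee$, over the anti-tempered $X$ in which $\sigma$ occurs, is $\dim\OO^\vee(\sigma)$.
Consequently, if \textup{(U)} holds for $\bfG$, then $\sigma$ occurs in an anti-tempered $X$ with $\OO^\vee_X=\OO^\vee(\sigma)$.
\end{lemma}
\begin{proof}
Let $\sigma^*$ be the Alvis--Curtis dual of $\sigma$.
Normalise the Haar measure so that the parahoric subgroup $P$ at $x$ has volume $q^{-(\dim\bfG+\dim\bfL_x)/2}|\bfL_x(\F_q)|$.
The Plancherel formula, applied to the character of $\sigma^*$, gives
$$\frac{\dim\sigma^*}{\mathrm{vol}(P)}=\sum_\Omega m_\Omega\,\mu(\Omega).$$
Here $\Omega$ runs over the finitely many families induced from the unitary twists of a unipotent discrete series of a Levi subgroup $\bfM$, and $m_\Omega\ge0$ is the multiplicity of $\sigma^*$.
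Let $q\to\infty$ through unramified extensions of degree $1$ modulo the order of the centre of $G^\vee$.
By Proposition \ref{prop:restriction} and its interpretation at $q\to 1$, the $m_\Omega$ do not change.
By (W1) the left side has order of magnitude $q^{\dim\OO^\vee(\sigma)/2}$.

The Hiraga--Ichino--Ikeda formula for the Plancherel density holds for unipotent representations \cite{opdam,fos}.
Write $\mathfrak g^\vee/\mathrm{Lie}\,Z(M^\vee)=\bigoplus_i\chi_i\otimes\mathrm{Sym}^{n_i}$ under a parameter in $\Omega$ with orbit $\OO^\vee$, so that $|\chi_i|=1$.
The formula says that the density is a positive constant, independent of $q$, times
$$q^{\dim\OO^\vee/2}\prod_i\frac{|1-\chi_iq^{-n_i/2}|}{|1-\chi_i^{-1}q^{-1-n_i/2}|}.$$
The product converges uniformly to a non-zero continuous function on $\Omega$.
So $\mu(\Omega)$ has order of magnitude $q^{\dim\OO^\vee/2}$.
Since $\sigma^*$ occurs in $\AZ(X)$ exactly when $\sigma$ occurs in $X$, the lemma follows.
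\end{proof}

\section{Classical Groups}\label{sec:classical}
\paragraph{Basic Notation}
In type $A$ every anti-tempered unipotent representation has the same types as a real one, so there is nothing to prove.
Let $\bfG$ have type $B$, $C$ or $D$.
Put $e=4$ if $\bfG$ is \emph{quaternionic}, that is, if the inner twist exchanges the two ends of the affine diagram, and put $e=2$ otherwise.
Up to isogeny, the maximal reductive quotients are products of two factors.
If $e=2$, both are symplectic or both are orthogonal.
If $e=4$, one is unitary and the other is symplectic or orthogonal over $\F_{q^2}$.

A cuspidal type attaches a parameter $r$ to each factor.
For a symplectic or orthogonal factor it is the defect of the symbols, an integer.
For a unitary factor it is $t+\frac12$, where the $2$-core has size $t(t+1)/2$.
Call the two parameters $r\ge r'$ and put $m_\pm=(r\pm r')/2$.
Let $W_n$ be the hyperoctahedral group.
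By \cite{lu95} we may take $\cW=W_n\ltimes\Z^n$ and $W_x=W_a\times W_{n-a}$.
For $s\in\{\pm1\}^n$ we may take $W_s=W_{n_+}\times W_{n_-}$, and the two factors of $Z(s)$ carry the generalised Springer series with parameters $m_\pm$.
When a parameter is $0$, this means that we have induced up from a group of type $D$, which has no effect on the partitions below.

\subsection{Symbols}
Write $\Sigma_i$ for the sum of the first $i$ terms of a sequence, and pad all partitions with zeros.
For a bipartition $\alpha=(\alpha^+,\alpha^-)$, let $z^r(\alpha)$ and $w^m(\alpha)$ be the decreasing rearrangements of the numbers
$$\alpha^\xi_j-j+\tfrac{1+\xi r}2\qquad\text{and}\qquad\alpha_j^\xi-2j+1+\xi m\qquad(\xi=\pm,\ j\ge1)$$
respectively.
For a sequence $w$ put $\langle w\rangle_i=e(w_i+i-\frac12)$.

Let $\lambda$ be an orthogonal (resp.\ symplectic) partition.
Group its even (resp.\ odd) parts into equal pairs $(p,p)$, counting zero as even.
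Let $\tilde\lambda$ be the sequence obtained on replacing each pair by $(p-1,p+1)$.
In this notation the formulas of \cite{lu84,ls} for the generalised Springer correspondence, including those for the spin groups, take a single form:
the bipartition $\tau$ in the series with parameter $m$ is attached to the orbit $\lambda$ with
\begin{equation}\label{eq:springer}
\langle w^m(\tau)\rangle=\tilde\lambda.
\end{equation}

The sequence $z=z^r(\alpha)$ is the Lusztig symbol of the unipotent representation labelled by $\alpha$, centred and sorted.
Let $c$ be the transpose of the partition of its Kawanaka wavefront set.
The usual rule (\cite[Theorem 11.2]{lu92}, \cite[Chapter 13]{carter}) becomes
\begin{equation}\label{eq:kawanaka}
\Sigma_i(c)=2\Sigma_i(z)+\tfrac{i^2}2+\varepsilon_i.
\end{equation}
For a unitary factor $\varepsilon_i=0$.
For a symplectic factor $\varepsilon_i=0$ if $i$ is even, and $\varepsilon_i=[z_i=z_{i+1}]-\frac12$ if $i$ is odd.
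For an orthogonal factor $\varepsilon_i=[z_i=z_{i+1}]$ if $i$ is even, and $\varepsilon_i=\frac12$ if $i$ is odd.
The bracket is $1$ if the equality holds and $0$ otherwise.

\begin{lemma}\label{lem:symbols}
Let $\sigma=\alpha\boxtimes\beta$ be a type, with $z=z^r(\alpha)$ and $z'=z^{r'}(\beta)$.
Let $\nu$ be the partition of $\OO^\vee(\sigma)$ and $c$ the transposed partition of $\OO(\sigma)$. Then
$$\tilde\nu=\langle z+z'\rangle,\qquad \Sigma_i(c)=\Sigma_i(\tilde\nu)+f_i+g_ih_i.$$
Here $f_i\in\Z$ and $g_i\in\{0,1\}$ depend only on $i$ and on the Dynkin type of $\bfG$.
The integer $h_i\in\{0,1,2\}$ counts the symplectic or orthogonal factors of $\bfL_x$ over $\overline\F_q$ whose symbol has equal $i$th and $(i+1)$th entries.
\end{lemma}
\begin{proof}
The special representation of a family is obtained by dealing the entries of the symbol alternately into two rows.
Truncated induction adds bipartitions part by part, and sends a partition $\mu$, viewed as a representation of a symmetric group, to $(\mu_1,\mu_3,\dots;\mu_2,\mu_4,\dots)$.
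For a unitary factor $\mu_i=2z_i+i-\frac12$.
So the ordinary Springer symbol of $j(E_\sigma)$ has entries $z_i+z_i'$ if $e=2$, and $2z_i+2z'_i+i-\frac12$ if $e=4$.
The first formula now follows from \eqref{eq:springer} for the split group.
The second is the sum of \eqref{eq:kawanaka} over the factors, each counted twice if $e=4$.
\end{proof}

Let $s\in\{\pm1\}^n$ and $\tau=\tau^+\boxtimes\tau^-$, and write $\tau^+=(\gamma^{++},\gamma^{--})$ and $\tau^-=(\gamma^{+-},\gamma^{-+})$.
In \eqref{eq:mackey} the character $\chi$ is the product of the signs of the coordinates at which $s=-1$ and $x=\frac12$.
Therefore the multiplicity of $\alpha\boxtimes\beta$ in $\cE(s,\tau)$ is the coefficient of $\prod_\xi\mathsf s_{\alpha^\xi}[x^\xi]\prod_\eta\mathsf s_{\beta^\eta}[y^\eta]$ in
\begin{equation}\label{eq:schur}
\prod_{\xi,\eta=\pm}\mathsf s_{\gamma^{\xi\eta}}[x^\xi+y^\eta],
\end{equation}
where $\mathsf s$ denotes a Schur function and $x^\pm,y^\pm$ are four alphabets.
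Let $\lambda^\pm$ be the partition attached to $\tau^\pm$, and put $\lambda=\lambda^+\cup\lambda^-$.

\subsection{The Wavefront Set}
\begin{lemma}\label{lem:clupper}
Every type in $\cE(s,\tau)$ satisfies $\nu\ge\lambda$.
\end{lemma}
\begin{proof}
Fix $i_+,i_-\ge0$ and put $i=i_++i_-$.
Let $i_{\xi\eta}$ be the number of entries that come from $\gamma^{\xi\eta}$ among the first $i_\pm$ entries of $w^{m_\pm}(\tau^\pm)$.
Put $a_\xi=i_{\xi+}+i_{\xi-}$ and $b_\eta=i_{+\eta}+i_{-\eta}$.
A constituent of $\mathsf s_\mu\mathsf s_{\mu'}$ lies between $\mu\cup\mu'$ and $\mu+\mu'$ in the dominance order, so \eqref{eq:schur} gives
$$\sum_{\xi,\eta}\Sigma_{i_{\xi\eta}}(\gamma^{\xi\eta})\le\sum_\xi\Sigma_{a_\xi}(\alpha^\xi)+\sum_\eta\Sigma_{b_\eta}(\beta^\eta).$$
The first $j$ entries in row $\xi$ have sum $\Sigma_j(\alpha^\xi)-\frac{j^2}2+\frac{\xi rj}2$ for $z^r$, and $\Sigma_j(\alpha^\xi)-j^2+\xi mj$ for $w^m$.
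Moreover
$$i_+^2+i_-^2-2\sum i_{\xi\eta}^2=i^2-\sum a_\xi^2-\sum b_\eta^2.$$
Hence $\Sigma_{i_+}(\tilde\lambda^+)+\Sigma_{i_-}(\tilde\lambda^-)\le\Sigma_i(\tilde\nu)\le\Sigma_i(\nu)$.
Each $\Sigma_j(\lambda^\pm)$ is either $\Sigma_j(\tilde\lambda^\pm)$ or the mean of $\Sigma_{j-1}(\tilde\lambda^\pm)$ and $\Sigma_{j+1}(\tilde\lambda^\pm)$.
As $\Sigma_i(\nu)$ is concave in $i$, we may remove the tildes.
\end{proof}

Define $w$ by $\langle w\rangle=\tilde\lambda$, and put $\delta_i=w_i-w_{i+1}=1+(\tilde\lambda_i-\tilde\lambda_{i+1})/e$.

\begin{lemma}\label{lem:cllower}
There is a type in $\cE(s,\tau)$ with $\nu=\lambda$ such that $h_i=\max(0,2-\delta_i)$ for all $i$ if $e=2$, and $h_i=2[\delta_i\le1]$ for all $i$ if $e=4$.
\end{lemma}
\begin{proof}
Obtain $\tilde\lambda$ by shuffling $\tilde\lambda^+$ and $\tilde\lambda^-$, keeping each pair $(p-1,p+1)$ together.
Among equal non-zero parts take those of $\lambda^+$ first.
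Take the zero parts two at a time from $\lambda^+$ and $\lambda^-$ in turn.
By \eqref{eq:springer} the $i$th term comes from a part $\ell_i$ of one of the four partitions, say $\gamma^{\xi_i\eta_i}$.
A term of $\tilde\lambda^+$ and a term of $\tilde\lambda^-$ share exactly one of the two signs, so $w_i=\ell_i+\zeta_i+\zeta_i'$, where
$$\zeta_i=\tfrac{1+\xi_ir}2-\#\{j\le i:\xi_j=\xi_i\},\qquad \zeta'_i=\tfrac{1+\eta_ir'}2-\#\{j\le i:\eta_j=\eta_i\}.$$

We claim that $w=z+z'$ for two weakly decreasing sequences such that $z_i-\zeta_i\in\Z$, and such that $z_i=z_j$ with $i<j$ only if $j=i+1$ and $\xi_i\ne\xi_j$, and likewise for $z'$ and $\eta$.
It suffices to say how each gap $\delta_i$ is shared.

Let $e=2$, so that the $\delta_i$ are non-negative integers.
If $\delta_i\ge2$, give both sequences a positive integral gap.
If $\delta_i=0$, we are inside a pair $(p-1,p+1)$; both signs change and the neighbouring gaps are at least $2$.
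Along a maximal run of gaps equal to $1$, give the gap to $z$ and to $z'$ alternately.
In such a run both signs change at each step, except at a passage between $\lambda^+$ and $\lambda^-$, where exactly one changes.
Choose the alternation so that the zero gap goes to the sign that changes there.
A run of non-zero parts has at most one passage.
In a run of zero parts the passages come at every second step and the signs have period $4$, so all passages impose the same choice.

Let $e=4$.
Then $\delta_i\in\frac12\Z_{>0}$, and $\delta_i\notin\Z$ exactly when the sign belonging to the unitary factor changes.
Give the non-unitary sequence the gap $1$ if $\delta_i\ge\frac32$, and the gap $0$ otherwise.
If $\delta_i=\frac12$, we are inside a pair and both signs change.
If $\delta_i=1$, we are between equal odd parts.
The odd parts of each $\lambda^\pm$ are distinct, so this is a passage, and the non-unitary sign changes.
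Two such gaps are never adjacent.
This proves the claim.

The integers $p_i=z_i-\zeta_i$ decrease weakly along each set $\{i:\xi_i=\xi\}$, and the $p_i'=z_i'-\zeta_i'$ along each set $\{i:\eta_i=\eta\}$.
Their sum $\ell_i$ is eventually zero, and each pair of signs occurs infinitely often.
So after moving an integer constant from $z$ to $z'$, both are eventually zero.
Let $\alpha^\xi$ and $\beta^\eta$ be the resulting partitions, so that $z=z^r(\alpha)$ and $z'=z^{r'}(\beta)$.
We have written each $\gamma^{\xi\eta}$ as a sum of two partitions, and each $\alpha^\xi$ and $\beta^\eta$ as a union of two of these.
Since $\mathsf s_{\mu+\mu'}$ and $\mathsf s_{\mu\cup\mu'}$ occur in $\mathsf s_\mu\mathsf s_{\mu'}$, the type $\alpha\boxtimes\beta$ occurs in \eqref{eq:schur}.
It has $\nu=\lambda$ by Lemma \ref{lem:symbols}, and the stated $h_i$ by construction.
\end{proof}

\begin{theorem}\label{thm:classical}
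Let $\bfG$ be classical. Then \textup{(U)} holds, and every anti-tempered $X$ has a leading type, whose geometric orbit is the one given in Theorem \ref{thm:formula}.
\end{theorem}
\begin{proof}
If $X$ is anti-discrete then $s\in\{\pm1\}^n$ and $\lambda$ is not very even.
So (U) follows from Proposition \ref{prop:restriction} and Lemmas \ref{lem:clupper} and \ref{lem:induction}.

Let $X$ be anti-tempered.
Coordinates of $s$ other than $\pm1$ correspond to general linear factors of a Levi subgroup from which $X$ is induced.
Twisting these factors, we see that $X$ has the same types as a sum of anti-tempered representations with the same orbit and with $s\in\{\pm1\}^n$.
So $X$ contains a type $\sigma$ as in Lemma \ref{lem:cllower}, and $\OO^\vee(\sigma)=\OO_X^\vee$.

Let $e=2$.
Every type with $\nu=\lambda$ has $h_i\ge\max(0,2-\delta_i)$, since the gaps of $z$ and $z'$ add up to $\delta_i$.
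This applies to the type of the split group given by (W4).
By Lemma \ref{lem:symbols} the partition of $\OO(\sigma)$ dominates that of $d(\OO^\vee_X)$, so the two orbits are equal by (W2).

Let $e=4$, and let $c^\circ$ be the transposed partition of $d(\OO^\vee_X)$.
By the previous case, $c^\circ$ is given by Lemma \ref{lem:symbols} with $h_i=0$ if $\tilde\lambda_i>\tilde\lambda_{i+1}$, and $h_i\in\{1,2\}$ otherwise.
Hence $\Sigma_i(c)-\Sigma_i(c^\circ)\in\{0,1\}$ for our type $\sigma$.
For every type of a quaternionic group all parts of $c$ are even, and for every type of $X$ we have $c\ge c^\circ$.
The partition $c$ of $\sigma$ is the smallest one with these two properties.
Of two very even orbits with the same partition at most one has a $k$-point here, so $\sigma$ is leading.
\end{proof}

\section{Exceptional Groups}\label{sec:exceptional}
\paragraph{Basic Notation}
Let $\bfG$ be exceptional.
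We take the closure order, the families, the Springer correspondence and the names $\phi_{d,b}$ from \cite[Chapter 13]{carter}.
We take the generalised Springer correspondence from \cite{spalt} and \eqref{eq:springer}, and saturations and Sommers duals from the tables of \cite{sommers}.
Representations of $W(D_n)$ are written $\{\alpha,\beta\}$.

Suppose that $\cW$ has type $\tilde F_4$.
This happens for the Iwahori blocks of $F_4$ and $E_7^*$, and for the block of $E_8$ with cuspidal type on $D_4$, which we denote by $E_8/D_4$.
Let $t_0,\dots,t_4$ be the simple reflections in order, with $t_0,t_1,t_2$ long.
The long and short parameters of the three blocks are $(1,1)$, $(2,1)$ and $(1,4)$.
Let $V$ be the reflection representation of $W_0$.
Let $\epsilon_L$ and $U_L$ be its non-trivial irreducible representations, of dimensions $1$ and $2$, on which the short reflections act trivially, and define $\epsilon_S$ and $U_S$ symmetrically.
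Juxtaposition denotes the tensor product.
The groups $W_s$ of rank $4$ are $F_4$, $B_3A_1$, $A_2A_2$, $A_3A_1$ and $C_4$, the last of which contains all short reflections.

\subsection{Rigid Representations and the Upper Bound}
Call an anti-tempered $X$ \emph{rigid} if it is not induced from an anti-tempered representation of a proper Levi subgroup.

\begin{lemma}\label{lem:rigid}
If $X(s,\n,\rho)$ is rigid, then $Z(s)$ is semisimple and $\n$ is regular in its factors of type $A$.
In its other classical factors, $\n$ has only parts of good parity, each with multiplicity at most $2$.
If $\bfG$ is exceptional and $X$ is not real, then $(Z(s),\n)$ is in Table \ref{tab:rigid}.
\end{lemma}
\begin{proof}
Let $R$ be the reductive centraliser of $(s,\n)$.
The group $\pi_0(R)$ acts on a maximal torus of $R^\circ$, preserving a Borel subgroup.
If it fixes a non-zero cocharacter, then the centraliser of that cocharacter is a proper Levi subgroup with the same component group, and $X$ is induced from it.
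The sum of the positive coroots of $R^\circ$ is always fixed.
So $R^\circ$ is a torus with no fixed cocharacter, and the list follows from the known centralisers.
\end{proof}

\begin{table}[ht]
\centering\small
\begin{tabular}{llll}
$G^\vee$&$Z(s)$&$\n$&$\OO^\vee$\\ \hline
$G_2$&$A_2$, $A_1A_1$&&$G_2(a_1)$\\ \hline
$F_4$&$B_4$&$(9),(7,1,1),(5,3,1)$&$F_4(a_1),B_3,F_4(a_3)$\\
&$C_3A_1$&$(6),(4,2)$&$F_4(a_2),F_4(a_3)$\\
&$A_2A_2$, $A_3A_1$&&$F_4(a_3)$\\ \hline
$E_6$&$A_5A_1$, $A_2A_2A_2$&&$E_6(a_3),D_4(a_1)$\\ \hline
$E_7$&$D_6A_1$&$(11,1),(9,3),(7,5)$&$E_7(a_3),E_7(a_4),E_7(a_5)$\\
&&$(7,3,1,1),(5,5,1,1)$&$D_5(a_1)+A_1,\ A_4+A_1$\\
&&$(5,3,3,1)$&$A_3+A_2+A_1$\\
&$A_7$, $A_5A_2$, $A_3A_3A_1$&&$E_6(a_1),E_7(a_5),A_4+A_1$\\ \hline
$E_8$&$D_8$&$(15,1),(13,3),(11,5),(9,7)$&$E_8(a_4),E_8(a_5),E_8(a_6),E_8(b_6)$\\
&&$(11,3,1,1),(9,5,1,1),(9,3,3,1)$&$D_7(a_1),D_7(a_2),D_5+A_2$\\
&&$(7,7,1,1),(7,5,3,1),(5,5,3,3)$&$A_6,E_8(a_7),A_4+A_2$\\
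&$E_7A_1$&$E_7,E_7(a_1),E_7(a_2),E_7(a_3)$&$E_8(a_3),E_8(b_4),E_8(b_5),D_7(a_1)$\\
&&$E_7(a_4),E_7(a_5)$&$D_5+A_2,\ E_8(a_7)$\\
&&$E_6(a_1),A_4+A_1$&$E_6(a_1)+A_1,\ A_4+2A_1$\\
&$E_6A_2$&$E_6,E_6(a_1),E_6(a_3)$&$E_8(b_5),E_8(b_6),E_8(a_7)$\\
&&$D_4(a_1)$&$D_4(a_1)+A_2$\\
&$D_5A_3$&$(9,1),(7,3),(5,3,1,1)$&$D_7(a_2),E_8(a_7),A_4+2A_1$\\
&$A_8$, $A_7A_1$&&$E_8(a_6),\ E_6(a_1)+A_1$\\
&$A_4A_4$, $A_5A_2A_1$&&$E_8(a_7)$
\end{tabular}
\caption{Rigid parameters that are not real. The regular components of $\n$ in factors of type $A$ are omitted. All the orbits $\OO^\vee$ are special; compare the tables of \cite{ciu}.}
\label{tab:rigid}
\end{table}

\begin{proposition}\label{prop:upper}
The bound \textup{(U)} holds for exceptional groups.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:induction} we may assume that $X$ is anti-discrete, and neither real nor supercuspidal.
So it appears in Table \ref{tab:rigid}, with $\n$ distinguished in $Z(s)$.
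Let $\sigma$ be a type of $X$ at a vertex, and put $u=\OO_X^\vee$ and $v=\OO^\vee(\sigma)$.
By Lemma \ref{lem:plancherel}, $\dim v\ge\dim u$.
For the orbits $u$ in question this implies $v\ge u$ in types $G_2$, $F_4$ and $E_6$.

\emph{The Iwahori block of a split group.}
By \cite{lu89} the two-sided cells $\mathbf c_u$ of the affine Weyl group are indexed by nilpotent orbits, with $a(\mathbf c_u)=b(u)$, and the Iwahori fixed vectors of $X$ come from a module of the asymptotic ring of $\mathbf c_u$.
Hence the cell $\mathbf c$ that contains the family of $\sigma$ satisfies $\mathbf c\ge\mathbf c_u$.
By (W1), $E_\sigma$ occurs in the spherical Arthur representation with parameter $v$, so $\mathbf c\ge\mathbf c_v$ also.
The $a$-values agree, so $\mathbf c=\mathbf c_v$.
The order on cells is the closure order \cite[Theorem 4]{bez}, and so $v\ge u$.

\emph{The other blocks of split $E_7$ and $E_8$.}
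The group of the family of $\sigma$ is non-trivial.
By \cite{lu09} its order is at most that of the adjoint component group of $v$.
Among the orbits $v$ with non-trivial component group, $\dim v\ge\dim u$ implies $v\ge u$, except for the pairs
$$(u,v)=(E_8(b_6),E_7(a_3)),\qquad(D_5+A_2,E_6(a_1))$$
in $E_8$.
For these the component group of $v$ has order $2$, so the block is $E_8/D_4$.
By \cite{sommers}, the types in this block with these two values of $v$ lie in the families obtained by truncated induction from the families of $D_6$ with wavefront sets $(5,5,1,1)$ and $(7,3,1,1)$.
So $\cE(s,\tau)$ would contain the character $\epsilon_S$ of $\langle t_2,t_3\rangle$ in the first case, and its sign character in the second.
(The other constituents of $H$ are excluded by Lemma \ref{lem:plancherel}.)
In the first case $W_s=C_4$, $\tau=(1,3)$ and $\cE(s,\tau)|_{W_0}=V\epsilon_L\oplus V\epsilon_LU_L$.
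In the second case $W_s=W_0$, and $\tau$ is $U_S$ or $V\epsilon_L$.
Now $t_3$ acts trivially on $U_L$ and on every character of $\langle t_2,t_3\rangle$ in $V\epsilon_L$, and $t_2$ acts trivially on $U_S$.
So neither pair occurs.

\emph{The form $E_7^*$.}
In the block with cuspidal type on ${}^2A_5$, both $u$ and $v$ lie in the chain $E_6(a_1)>A_4+A_1>A_4$.
In the Iwahori block the pairs to exclude are $(E_7(a_3),E_6)$ and $(E_7(a_5),D_5)$.
By \cite{sommers} they would force $\OO(\sigma)$ to be $(3A_1)''$ or $(A_3+A_1)''$.
The weighted Dynkin diagrams of these orbits are non-zero on the anisotropic kernel, so they have no $k$-point, whereas $\OO(\sigma)$ has one.
\end{proof}

\subsection{Leading Types of Rigid Representations}
We omit the trivial factors of $\tau$ on components of type $A$.
The following four rigid representations are exceptional:
\begin{equation}\label{eq:four}
\begin{array}{lll}
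Z(s)=D_6A_1,\ \n=(5,3,3,1):&\tau=\{33,-\}\text{ for }E_7,&\tau=(11,2)\text{ for }E_7^*;\\[2pt]
Z(s)=E_7A_1,\ \n=E_7(a_4):&\tau=\phi_{15,7}\text{ for }E_8,&\tau=V\epsilon_L\text{ for }E_8/D_4.
\end{array}
\end{equation}
The first of them is the example of \cite{cmo2}.

\begin{proposition}\label{prop:sharp}
Every rigid representation outside \eqref{eq:four} is sharp.
\end{proposition}
\begin{proof}
We go through Table \ref{tab:rigid}, leaving aside the supercuspidal representations.
The blocks are read off from \cite{lu95}.
Since $\OO^\vee$ is special, we need only a type with $\OO(\sigma)\ge d(\OO^\vee)$.

\medskip\noindent\emph{Step 1: distinguished orbits.}
Suppose that $\bfG$ is split, that $\OO^\vee$ is distinguished, and that its adjoint component group equals Lusztig's quotient.
Project the hyperspecial restrictions of the $X(s,\n,\rho)$ to the family with wavefront set $d(\OO^\vee)$.
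For fixed $s$ these projections are linearly independent, by the calculations of Reeder \cite{reeder} in the form given by the main theorem of \cite{ciu}.
For split groups this settles all distinguished orbits except $F_4(a_2)$, $E_7(a_4)$, $E_8(b_4)$ and $E_8(b_6)$.

\medskip\noindent\emph{Step 2: $\bfG$ is split and $\rho=1$.}
We leave the orbit $\n=A_4+A_1$ of $E_7A_1$ to Step 4(a).
In the other cases $\tau\otimes\sgn$ is special, and $j_{W_s}^W(\tau\otimes\sgn)$ is the Springer representation of the Sommers dual of $(\OO^\vee,s)$.
Its twist by $\sgn$ is a hyperspecial type of $X$, whose wavefront set is the smallest special orbit above this dual.
By \cite{sommers} that orbit is $d(\OO^\vee)$, except for $Z(s)=A_3A_3A_1$, for $Z(s)=A_7A_1$, and for $Z(s)=D_5A_3$ with $\n=(5,3,1,1)$.

\medskip\noindent\emph{Step 3: representations that are alone in their block.}
In each of the following cases $X$ is, up to twist, the only anti-tempered representation in its block with orbit $\OO^\vee$.
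The block contains a type $\sigma$ as shown, and its pair is $(d(\OO^\vee),\OO^\vee)$.
By Lemma \ref{lem:plancherel} it occurs in $X$.
\begin{center}\small
\begin{tabular}{llll}
Block&$\OO^\vee$&$\bfL_x$&$\WF(\sigma)$\\ \hline
$F_4/B_2$&$F_4(a_2)$&$B_2A_1$&$(3,1,1)\times(2)$\\
$E_6^*$&$D_4(a_1)$&${}^3D_4$&$(5,3)$\\
$E_7/D_4$; $E_8/D_4$&$E_7(a_4)$; $E_8(b_4)$&$D_4A_1A_1$&$(3,3,1,1)\times(2)\times(2)$\\
$E_7/D_4$; $E_8/D_4$&$A_4+A_1$; $E_6(a_1)+A_1$&$D_6A_1$&$(5,5,1,1)\times(2)$\\
$E_7/D_4$&$E_6(a_1)$&$E_7$&$d(\OO^\vee)$\\
$E_7^*/{}^2A_5$&$E_6(a_1)$; $A_4+A_1$&${}^2A_7$&$(3,2,1,1,1)$; $(5,2,1)$\\
$E_8/D_4$&$E_8(b_6)$; $D_7(a_2)$&$E_8$&$d(\OO^\vee)$\\
$E_8/E_6$&$E_8(b_6)$&$E_6A_2$&$D_4(a_1)\times(3)$\\
$E_8/E_7$&$E_6(a_1)+A_1$&$E_8$&$d(\OO^\vee)$\\
$E_8/E_7$&$D_7(a_2)$&$E_7A_1$&$(A_4+A_1)\times(2)$
\end{tabular}
\end{center}

\noindent\emph{Step 4: the rest of the Iwahori blocks of split $E_7$ and $E_8$.}

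(a) Let $(Z(s),\OO^\vee)$ be $(D_6A_1,A_4+A_1)$, $(D_8,D_7(a_2))$, $(E_7A_1,E_6(a_1)+A_1)$ or $(E_7A_1,A_4+2A_1)$.
There are two representations, given by $\tau_1$ and $\tau_2$ say.
As $s$ lies in a torus centralising $\n$, their sum has the same types as $H^*(\Bn)$.
The two Springer representations of $\OO^\vee$ are hyperspecial types with wavefront set $d(\OO^\vee)$, and $-1\in W$ acts on them by opposite signs.
It acts by a scalar on each $\Ind_{W_s}^W\tau_i$, so each of these contains one of the two.

(b) Let $Z(s)$ be $A_3A_3A_1$ or $A_7A_1$.
The type $\sigma=\{222,-\}\boxtimes\sgn$ on $D_6A_1$ has wavefront set $(5,5,1,1)\times(2)$ and pair $(d(\OO^\vee),\OO^\vee)$.
We have $b(\sigma)=13$, while the Springer representations of $\OO^\vee$ have $b=11$ and $b=12$.
So by (U), $\sigma$ does not occur in $H^*(\Bn)$.
Apart from the twists of $X$, the anti-tempered representations in this block with orbit $\OO^\vee$ have all their types in $H^*(\Bn)$.
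Now apply Lemma \ref{lem:plancherel}.

(c) Let $x$ and $s$ have order $2$, with odd pairing, and be as in the next table.
Then $W_{x,s}=S_l\times\{\pm1\}$, with $l=6$ in $E_7$ and $l=8$ in $E_8$, and $\chi(-1)=-1$.
The partition $\kappa$ occurs in $(\tau\otimes\sgn)|_{S_l}$, and $-1$ acts on $\tau\otimes\sgn$ by $-(-1)^{b(\kappa)}$.
By \eqref{eq:mackey}, $\sigma=j_{S_l}^{W_x}(\kappa)\otimes\sgn$ occurs in $X$.
\begin{center}\small
\begin{tabular}{lllllll}
$W_s$&$\tau$&$\OO^\vee$&$\bfL_x$&$\kappa$&$b(\kappa)$&$\WF(\sigma)$\\ \hline
$D_6A_1$&$\{4,11\}$&$D_5(a_1)+A_1$&$D_6A_1$&$(3,1^3)$&$6$&$(5,3,2,2)\times(2)$\\
$D_8$&$\{6,11\}$&$D_7(a_1)$&$D_8$&$(3,1^5)$&$15$&$(5,3,2^4)$\\
$E_7A_1$&$\phi_{21,6}$&$D_7(a_1)$&$D_8$&$(3,1^5)$&$15$&$(5,3,2^4)$\\
$D_8$&$\{4,31\}$&$A_6$&$E_7A_1$&$(3,2,2,1)$&$9$&$\ge(D_5(a_1)+A_1)\times(2)$\\
$D_8$&$\{31,22\}$&$A_4+A_2$&$E_7A_1$&$(4,3,1)$&$5$&$\ge E_7(a_4)\times(2)$
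\end{tabular}
\end{center}
In the first three rows $\WF(\sigma)$ is the orbit induced from $\kappa$.
In the last two, the orbit shown lies below every special orbit of $E_7$ with $b\le b(\kappa)$.
The saturations are $A_3+A_2$ (three times), $D_4+A_2$ and $D_5+A_2$, as required.

(d) Let $W_s=D_8$ and $\tau=\{53,-\}$, so that $\OO^\vee=D_5+A_2$.
Choose a second subsystem of type $D_8$ that meets the first in $D_4D_4$.
The two sets of coordinates on each $D_4$ differ by triality.
Now $\tau$ contains $\{22,-\}\boxtimes\{31,-\}$, which in the new coordinates is $\{22,-\}\boxtimes\{2,2\}$.
It is not stable under the exchange of the two factors.
So on the affine Weyl group of the second $D_8$, the module $\cE(s,\tau)$ contains the module described by \eqref{eq:schur} with
$$\mathsf s_{22}[x^++y^+]\,\mathsf s_2[x^++y^-]\,\mathsf s_2[x^-+y^+].$$
It therefore contains $\{222,2\}$ on $D_8$ and $\{211,1\}\boxtimes\sgn$ on $D_5A_3$.
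The first type has wavefront set $(5,5,3,3)$, with saturation $A_4+A_2$, as required.

The same calculation settles $W_s=D_5A_3$ with $\OO^\vee=A_4+2A_1$, where $\tau$ is $\{31,1\}$ or $\{3,11\}$.
In $E_8$ the multiplicity given by \eqref{eq:mackey} is symmetric in $(x,\sigma)$ and $(s,\tau)$, since exchanging them inverts $\chi$.
So $\cE(s,\{31,1\})$ contains $\{53,-\}\otimes\sgn$, whose wavefront set $(9,5,1,1)$ has saturation $D_7(a_2)$.
Next, as in (a), the type $\{222,2\}$ that we found occurs in a Springer representation of $D_5+A_2$.
These are $\phi_{4536,13}$ and $\phi_{840,14}$, and the action of $-1$ selects the second.
On $D_5A_3$ the representation $\{222,2\}$ contains $\{111,2\}\boxtimes\sgn$.
So $\cE(s,\{3,11\})$ contains the hyperspecial type $\phi_{840,14}\otimes\sgn$, whose wavefront set is $D_7(a_2)$.

(e) Let $W_s=E_6A_2$ and $\OO^\vee=D_4(a_1)+A_2$.
There are three representations $X_1,X_2,X_3$, with $\tau=\phi_{80,7},\phi_{90,8},\phi_{20,10}$.
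Induction from the Levi subgroup $D_5A_2$ shows that $X_1+X_2$ and $X_2+X_3$ have the same types as the trivial and the sign isotypic parts of $H^*(\Bn)$.
The Springer representation $\phi_{840,31}$ occurs only in the latter, so it occurs in $X_3$.
Its wavefront set is $E_8(b_6)$.

For $X_2$, take $x$ of type $E_6A_2$ such that the two $A_2$ factors are distinct lines for an Eisenstein structure on a $D_4$ lattice.
Then $W_{x,s}$ is the Weyl group of the orthogonal $D_4$, extended by a triality, and $\chi$ has order $3$.
The reflection representation of $W(D_4)$ has three extensions to $W_{x,s}$.
The real one occurs in $\phi_{6,1}$, and the other two occur in $\phi_{90,8}=\phi_{90,8}\otimes\sgn$.
So $(\phi_{6,1}\boxtimes1)\otimes\sgn$ occurs in $X_2$.
Its wavefront set $E_6(a_1)\times(3)$ has saturation $E_8(b_6)$.

\medskip\noindent\emph{Step 5: the remaining cases.}
These are listed in Table \ref{tab:f4}, where the two starred rows belong to \eqref{eq:four}.
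In each row $\sigma$ and $\chi\otimes\tau$ have a common constituent on $W_{x,s}$, so $\sigma$ occurs in $X$.
When $W_{x,s}$ is $W_s$ or $W_x$, the character $\chi$ is trivial and one just restricts the tensor product shown.
When it is $S_4\times\{\pm1\}$, the representations $\sigma$ and $\tau$ have a common constituent on $S_4$ and opposite signs at $-1$.
When it is $W_2\wr S_2$, the character $\chi$ is the sign of the exchange, and the common constituents in the two rows are $\epsilon_S$ and $V\epsilon_L$.
For $\tau=(11,2)=(\Lambda^2V)\epsilon_L$, take $x=(0,\frac12,\frac12,\frac12)$ and $s=(1,1,-1,-1)$ in the coordinates of $B_4$.
Then $W_{x,s}$ acts on the vector $e_1\wedge e_2$ of $\chi\otimes\tau$ by $\sgn$.
In each unstarred row the saturation of $\WF(\sigma)$ is $d(\OO^\vee)$.
\end{proof}

\begin{table}[ht]
\centering\footnotesize\setlength{\tabcolsep}{3pt}
\begin{tabular}{llllllll}
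Block&$W_s$&$\tau$&$\OO^\vee$&$\bfL_x$&$W_{x,s}$&$\sigma$&$\WF(\sigma)$\\ \hline
$F_4$&$C_4$&$(31,-)$&$B_3$&$A_1C_3$&$S_4\times\{\pm1\}$&$\sgn\boxtimes(1,2)$&$(2)\times(2,2,2)$\\ \hline
$E_6^*$&$A_1A_1$&$1$&$E_6(a_3)$&${}^3D_4$&$W_s$&$\phi_{2,2}$&$(3,3,1,1)$\\ \hline
$E_7^*$&$A_2A_2$&$1$&$E_7(a_5)$&${}^2E_6$&$W_s$&$(\Lambda^2V)\epsilon_L$&$D_4(a_1)$\\
&$A_3A_1$&$1$&$A_4+A_1$&${}^2E_6$&$W_s$&$V\epsilon_L$&$A_4+A_1$\\
&$B_3A_1$&$(3,-)$&$E_7(a_3)$&${}^2E_6$&$W_s$&$\phi_{9,2}$&$A_2$\\
&&$(-,3)$&$E_7(a_4)$&${}^2E_6$&$W_s$&$V\epsilon_S$&$A_2+2A_1$\\
&&$(2,1)$&$E_7(a_5)$&${}^2E_6$&$W_s$&$VU_LU_S$&$D_4(a_1)$\\
&$C_4$&$(4,-)$&$E_7(a_3)$&${}^2E_6$&$W_s$&$U_L$&$A_2$\\
&&$(22,-)$&$E_7(a_5)$&${}^2E_6$&$W_s$&$U_LU_S$&$D_4(a_1)$\\
&&$(31,-)$&$E_7(a_4)$&$A_1(q^2)\,{}^2D_4$&$S_4\times\{\pm1\}$&$\sgn\boxtimes(1,2)$&$(2)^2\times(3,3,1,1)$\\
&&$(21,1)$&$D_5(a_1)+A_1$&$A_1(q^2)\,{}^2D_4$&$S_4\times\{\pm1\}$&$\sgn\boxtimes(-,21)$&$(2)^2\times(5,3)$\\
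&&$(211,-)$&$D_5(a_1)+A_1$&${}^2A_7$&$W_2\wr S_2$&$(-,22)$&$(4,3,1)$\\
&&$(1,3)$&$A_3+A_2+A_1$&${}^2A_7$&$W_2\wr S_2$&$(111,1)$&$(5,3)$\\
\hfill$\star$&&$(11,2)$&$A_3+A_2+A_1$&$A_3(q^2)A_1$&order $16$&$\sgn$&regular\\ \hline
$E_8/D_4$&$F_4$&$\epsilon_L$&$D_7(a_1)$&$D_4A_3$&$W_x$&$\sgn$&$(3,3,1,1)\times(4)$\\
&&$VU_L$&$D_7(a_1)$&$D_5A_1A_1$&$W_x$&$\sgn$&$(5,3,1,1)\times(2)^2$\\
&&$U_S$&$D_5+A_2$&$D_8$&$W_x$&$(-,4)$&$(5,5,3,3)$\\
\hfill$\star$&&$V\epsilon_L$&$D_5+A_2$&$D_5A_3$&$W_x$&$\sgn$&$(5,3,1,1)\times(4)$\\
&$B_3A_1$&$(111,-)$&$A_4+2A_1$&$E_8$&$W_s$&$U_S\epsilon_L$&$D_7(a_2)$\\
&&$(11,1)$&$A_4+2A_1$&$D_8$&$S_4\times\{\pm1\}$&$(-,211)$&$(9,5,1,1)$
\end{tabular}
\caption{Types in the blocks with $\cW$ of type $\tilde F_4$ or $\tilde G_2$.}
\label{tab:f4}
\end{table}

\begin{proposition}\label{prop:four}
Each representation in \eqref{eq:four} has a leading type. Its geometric orbit is $A_4+A_1$ in type $E_7$, and $A_4+2A_1$ in type $E_8$.
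\end{proposition}
\begin{proof}
In all four cases $b(\OO^\vee)=13$ and $d(\OO^\vee)=A_4+A_2$, and the orbit in the statement is the unique maximal orbit strictly below $A_4+A_2$.
So it suffices to find a type with $a(\sigma)=13$ and the stated orbit, and to show that no type in $\cE(s,\tau)$ has $\OO(\sigma)=A_4+A_2$.

For $E_7^*$ and $E_8/D_4$ the required types are in the starred rows of Table \ref{tab:f4}.
In each of these blocks, the only type at a vertex with orbit $A_4+A_2$ has $W_x=B_4$.
It is $(111,1)$ for $E_7^*$ and $(-,4)$ for $E_8/D_4$.
The first is excluded because $-1$ acts trivially on $\chi\otimes(11,2)$.
The second is excluded because $V\epsilon_L$ is irreducible on $B_4$.

For the two Iwahori-spherical representations we use the restrictions
$$\phi_{15,7}|_{D_6A_1}=\{33,-\}\boxtimes\sgn\ \oplus\ \{3,3\}\boxtimes1,\qquad\phi_{15,7}|_{S_8}=(8)\oplus(4,4).$$
Restrict $\cE(s,\tau)$ to the affine Weyl group of a subsystem $D_6A_1\subset E_7$ (resp.\ $D_8\subset E_8$) whose factor of type $D$ contains the $A_1$ of $Z(s)$.
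The result contains the module given by
\begin{equation}\label{eq:macdonald}
\mathsf s_\gamma[x^++y^+]\,\mathsf s_1[x^++y^-]\,\mathsf s_1[x^-+y^+],
\end{equation}
with $\gamma=(2,2)$ and the sign character on $A_1$ (resp.\ with $\gamma=(3,3)$).
So $X$ contains $\sgn$ on $A_3A_3A_1$ (resp.\ $\{221,-\}\boxtimes\sgn$ on $D_5A_3$).
These types have the same wavefront sets as those in the starred rows.

Now let $\sigma$ be a type at a vertex with $\OO(\sigma)=A_4+A_2$.
If the vertex is not of type $D_8$, then $\sigma$ is alone in its family and contains the sign character of $W(A_4)$.
As $s$ acts with order $2$, the group $W(A_4)\cap W_{ws}$ contains a $W(A_2)$ for every $w$, and $\chi$ is trivial on it.
But $\tau$ does not contain the sign character of $W(A_2)$.
At the vertex $D_8$, the type $\sigma$ is $\{221,21\}$, $\{211,22\}$ or $\{222,2\}$, and \eqref{eq:mackey} has two terms.
By the restrictions above, every constituent of the first term has a part of size at least $3$, and every constituent of the second has at most two parts in each partition.
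So $\sigma$ does not occur.
\end{proof}

\subsection{Induced Representations}
\begin{theorem}\label{thm:exceptional}
Let $\bfG$ be exceptional. Then every anti-tempered $X$ has a leading type, whose geometric orbit is the one given in Theorem \ref{thm:formula}.
\end{theorem}
\begin{proof}
We may assume that $X$ is induced from a rigid $X_M$, with $\bfM\ne\bfG$.
If $X_M$ is real up to a twist, then $X$ has the same types as a sum of real representations with the same orbit, so it is sharp.
Otherwise $\bfM$ has a factor that is not of type $A$, and on this factor $X_M$ is one of the non-real representations described in Lemma \ref{lem:rigid}.
If $X_M$ is sharp and $\OO^\vee_X$ is special, then $X$ is sharp by \eqref{eq:mw}.
By Theorem \ref{thm:classical} and Proposition \ref{prop:sharp}, this leaves one case in $E_7^*$ and the seven cases of the following table.
\begin{center}\footnotesize
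\begin{tabular}{lllllll}
$\bfG$&$\OO^\vee_X$&$\bfM$&$\bfM_x$&Orbit of $\bfM_x$&$\bfL_x$&Induced orbit\\ \hline
$F_4$&$C_3(a_1)$&$B_3$&$B_2$&$(3,1,1)$&$C_3A_1$&$(4,2)\times(2)$\\
$F_4$&$B_2$&$C_3$&$B_2A_1$&$(3,1,1)\times(1,1)$&$B_4$&$(5,3,1)$\\
$E_8$&$D_6(a_2)$&$D_7$&$D_4A_3$&$(3,3,1,1)\times(2,1,1)$&$D_8$&$(7,5,3,1)$\\
$E_8$&$E_6(a_3)+A_1$&$E_6A_1$&$D_4$&$(3,3,1,1)$&$E_6A_2$&$E_6(a_3)\times(3)$\\
$E_8$&$E_7(a_5)$&$E_7$&$E_6$&$D_4(a_1)$&$E_7A_1$&$E_7(a_5)\times(2)$\\
$E_8$&$A_3+A_2+A_1$&$E_7$&$A_7$&$(5,3)$&$D_8$&$(9,7)$\\
$E_8$&$A_3+A_2+A_1$&$E_7$&$A_3A_3A_1$&regular&$A_7A_1$&regular
\end{tabular}
\end{center}
In the sixth row $\rho=1$, and in the seventh $X_M$ is the representation in \eqref{eq:four}.

We claim that $X_M$ has a type on $\bfM_x$ whose wavefront set is at least the orbit shown.
In the first six rows $X_M$ has a hyperspecial type with wavefront set $d(\OO^\vee_{X_M})$.
For $E_6$ and $E_7$ we saw this in Steps 1 and 2 above.
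For each of the three classical groups there are two representations $X_M$ up to twist; the argument of Step 2 applies to the one with $\rho=1$, and that of Step 3 to the other.
The hyperspecial family is obtained bijectively by truncated induction from a family on $B_2$, $B_2$, $D_4A_1$, $D_4$, $E_6$ and $A_4A_2$ respectively.
So $X_M$ contains a member of this smaller family, and the claim follows by passing up to $\bfM_x$.
In the seventh row the claim was shown after \eqref{eq:macdonald}.

Hence $X$ has a type on $\bfL_x$ whose wavefront set is at least the induced orbit.
In each row the Sommers dual of that orbit is $\OO_X^\vee$.
Its saturation is $d(\OO_X^\vee)$ in the first six rows.
In the seventh it is $E_6(a_1)+A_1=\Ind(A_4+A_1)$, which is $\gWF(X)$ by \eqref{eq:mw}.
So the type is leading.

In the remaining case $\bfG=E_7^*$, the group $\bfM$ is quaternionic of type $D_6$, and $\{\lambda^+,\lambda^-\}=\{(5,3),(3,1)\}$, so that $\OO^\vee_X=A_3+A_2$.
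Theorem \ref{thm:classical} and \eqref{eq:mw} give $\gWF(X)=\Ind(3,3,2,2,1,1)=D_5(a_1)$.
The orbit $d(\OO_X^\vee)=D_5(a_1)+A_1$ has no $k$-point, so no anti-tempered representation with this $\OO_X^\vee$ is sharp.
They therefore all fall under the present case, and all have the same types.
The Steinberg representation of $A_1(q^2)\,{}^2D_4$ has the pair $(D_5(a_1),A_3+A_2)$, and it occurs in $X$ by Lemma \ref{lem:plancherel}.
\end{proof}

\subsection{Proof of the Main Theorems}\label{sec:proof}
\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:formula}]
We may assume that $\bfG$ is simple.
Let $X$ be irreducible, and let $I$ be as in Section \ref{sec:types}.
By Theorems \ref{thm:classical} and \ref{thm:exceptional} each limit of $X$ has a leading type.
For fixed $\bfG$ and $\OO_X^\vee$, the geometric orbits of these types take at most two values, and the two are comparable.
Let $\sigma$ be one of these types with the largest orbit.
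It occurs in $I$, and $\OO^\vee(\sigma)=\OO_X^\vee$.
By (U) it does not occur in any composition factor other than $X$, so it occurs in $X$.
Every type $\sigma'$ of $X$ occurs in a limit, so $\OO(\sigma')\le\OO(\sigma)$ and $\OO^\vee(\sigma')\ge\OO^\vee(\sigma)$.
Both theorems now follow from (W3) and (W2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spherical}]
If $X$ is spherical then so is one of its limits, and that limit has $\rho=1$.
For split groups the exceptions in Theorem \ref{thm:formula} occur only in $E_7$ and $E_8$, and they have $\rho\ne1$.
\end{proof}

\section{A Depth-0 Representation with Two Wavefront Orbits}\label{sec:example}
\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $\bfG=\mathrm{Sp}_{12}$.
Let $c$ be an edge of the building with reductive quotient $\mathrm{Sp}_2\times\mathrm{GL}_2\times\mathrm{Sp}_6$.
Its ends $x$ and $y$ have reductive quotients $\mathrm{Sp}_6\times\mathrm{Sp}_6$ and $\mathrm{Sp}_2\times\mathrm{Sp}_{10}$.
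Choose $\theta_1,\theta_2\in\overline\F_q^\times$ of order $q+1$ with $\theta_1\ne\theta_2^{\pm1}$, and $\theta_3$ of order $q^3+1$.
Their Frobenius orbits define regular elliptic semisimple classes in the duals of the three factors.
Let $\sigma_1\boxtimes\sigma_2\boxtimes\sigma_3$ be the corresponding Deligne--Lusztig representation.
It is irreducible, cuspidal and generic, and $\sigma_2$ is self-dual.

The semisimple class of $\sigma_1\boxtimes\sigma_2$ in the dual of $\mathrm{Sp}_6$, and that of $\sigma_2\boxtimes\sigma_3$ in the dual of $\mathrm{Sp}_{10}$, each have centraliser $\mathrm U_2$ times a torus.
So each of the two Harish-Chandra inductions has two constituents.
By \cite[Theorem 11.2]{lu92}, one has regular wavefront set.
The wavefront set of the other has Springer representation $j_{W(A_1)}(\sgn)$, the reflection representation, and so it is subregular.

By \cite{morris1,morris2}, the block of $\sigma_1\boxtimes\sigma_2\boxtimes\sigma_3$ is equivalent to the category of modules of the Hecke algebra of the infinite dihedral group with parameter $q$.
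The generators $T_x$ and $T_y$ satisfy only their quadratic relations, and the two eigenvalues of each correspond to the two constituents above.
Let $X$ be given by the one-dimensional module that selects the regular constituent at $x$ and the subregular constituent at $y$.
Then $X$ is irreducible of depth $0$, and
$$\WF(X^{\bfU_x})=(6)\times(6),\qquad \WF(X^{\bfU_y})=(2)\times(8,2).$$
Every vertex $z$ with $X^{\bfU_z}\neq0$ is conjugate to a vertex on the line spanned by $c$, and hence to $x$ or $y$.
The description (W3) of the wavefront sets holds for all representations of depth $0$ \cite{okada}.
So $\gWF(X)$ consists of the maximal elements among $(6,6)$ and $(8,2,2)$, and these two partitions are incomparable.
\end{proof}

\end{document}
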